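\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Enc}{Enc}

\title{Probabilistically Checkable Proofs\\ with linear length and subpolynomial locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A probabilistically checkable proof (PCP) is a proof that a randomized verifier can check by reading only a few of its bits. The number of bits read is the locality of the verifier.

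For satisfiability of circuits of size $s$, constant locality is possible with proofs of quasi-linear length. Proofs of linear length have been known only with locality $s^{\eps}$, where the constant in the length grows as $\eps$ decreases. It has been open whether linear length is compatible with locality $s^{o(1)}$.

We construct PCPs of length $s+o(s)$ and locality $2^{\tilde O(\sqrt{\log s})}$. For a 3CNF formula, the proof is a satisfying assignment, followed by a string much shorter than the formula.

The construction folds a high dimensional tensor code onto a single group that carries many commuting actions, in a way that resembles left-right Cayley complexes. The local views of the folded code are Kronecker products applied to the witness. We show that such views need not be written down, because each of their entries can be computed from a few bits of a short proof.
\end{abstract}

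\section{Introduction}

A probabilistically checkable proof (PCP) is a proof that comes with a local verifier. The verifier tosses coins, reads $q$ bits of the proof, and decides. It always accepts a correct proof, and it rejects every purported proof of a false claim with probability at least one half. We call $q$ the locality.

An ordinary proof that a circuit of size $s$ is satisfiable lists the values of its $s$ wires. A basic question is how much longer the proof must be in order to be locally checkable. Constant locality is possible with length $s\cdot\mathrm{polylog}\,s$ \cite{BS08,Din07}. For linear length, the best result is that of Ben-Sasson, Kaplan, Kopparty, Meir and Stichtenoth \cite{BKKMS}: for each fixed $\eps>0$ there are PCPs of length $O_\eps(s)$ and locality $s^\eps$. The hidden constant is unbounded as $\eps\to0$. To the best of our knowledge, no PCP of linear length and locality $s^{o(1)}$ was known.

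We construct such a PCP. Logarithms are to base two.

\begin{theorem}\label{thm:main}
There is a polynomial-time non-adaptive verifier with the following properties. Its input is a 3CNF formula $\varphi$ with $n$ variables and $M$ clauses, where $s=n+M$ is sufficiently large, and a parameter
\[
6\sqrt{\log\log s/\log s}\;\le\;\delta\;\le\;1/10 .
\]
It has oracle access to $x\in\{0,1\}^n$ and to a string $\pi$ of at most $s^{1-\delta^2/4}$ bits. It tosses $O(\log s)$ coins and reads $s^{O(\delta\log(1/\delta))}$ bits of $(x,\pi)$.
\begin{itemize}
\item If $x$ satisfies $\varphi$, then for some $\pi$, computable in polynomial time from $\varphi$ and $x$, $\Pr[\mathrm{accept}]=1$.
\item If no satisfying assignment is within Hamming distance $s^{1-\delta}$ of $x$, and in particular if $\varphi$ is unsatisfiable, then for every $\pi$, $\Pr[\mathrm{reject}]\ge 1/2$.
\end{itemize}
\end{theorem}

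The smallest allowed $\delta$ gives the result announced in the title.

\begin{corollary}\label{cor:circuit}
Satisfiability of fan-in two Boolean circuits with a total of $s$ inputs and gates has a PCP of length $s+O(s/\log^9 s)$ bits and locality $2^{O(\sqrt{\log s}\,(\log\log s)^{3/2})}$.
\end{corollary}

Compared with \cite{BKKMS}, the locality drops from polynomial to subpolynomial, and the constant in the length drops to $1+o(1)$. We do not reach constant or polylogarithmic locality, and linear length in those regimes is not settled here.

The theorem also has a consequence for codes. Testing a random LDPC code requires a linear number of queries \cite{BHR}. A vanishing amount of extra redundancy changes this.

\begin{corollary}\label{cor:ldpc}
Let $C\subseteq\F_2^n$ be defined by $O(n)$ parity checks of weight $O(1)$. One can append $o(n)$ bits to each codeword so that the following holds. A tester with locality $2^{\tilde O(\sqrt{\log n})}$ accepts all extended codewords, and rejects with probability at least $1/2$ every word whose first $n$ bits have relative distance more than $2^{-\sqrt{\log n}}$ from $C$.
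\end{corollary}

\subsection*{Tensor codes, folded onto one group}

Our construction has a parallel in the locally testable codes of Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM}. Tensor codes are useful for local testing, but a Cartesian product is expensive. In \cite{DELLM} the product of two Cayley graphs is replaced by one copy of the group, on which left and right multiplication act and commute. The local views remain tensor codewords, while the size stays linear. Moreover, commutation creates dependencies among the constraints, so that one violation forces many.

We work with $k\approx\log s$ commuting directions in place of two. We do not use the codes of \cite{DELLM} themselves, and our global distance comes from a degree bound, where theirs comes from expansion.

\paragraph{The Folded Cube.}
Write the witness as a table $f$ on $\{0,1\}^k$, and let $N=2^k$. Nonlinear constraints on $f$ can be checked through its multilinear extension. However, a product grid on which the products of such extensions have distance contains at least $3^k$ points.

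We replace the grid by the additive group of a field $\F$ of characteristic two, on which $k$ translations $z\mapsto z+e_i$ act. There are polynomials $y_1,\dots,y_k$ such that the $i$-th translation adds $1$ to $y_i$ and fixes the others. Each orbit is thus a shifted copy of the Boolean cube. On one orbit, the extension of $f$ is the image of $f$ under a Kronecker product of $2\times2$ matrices. Globally, it is a univariate polynomial of degree at most $kN/2$. Hence $O(k)$ orbits already give distance, also for products of a few extensions.

\paragraph{The Proof.}
The prover supplies these local views, for the witness and for several auxiliary tables. To certify a Kronecker product, it supplies the results of applying the factors one block at a time, each encoded by a tensor code of rate close to one. An operation along one axis commutes with the encoding along the other axes. So an incorrect step is incorrect on many lines, and the verifier can catch it. This gives a PCP of length $N\cdot\mathrm{polylog}\,N$.

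\paragraph{Not writing the proof down.}
Soundness holds against every string, however that string is represented. It therefore suffices to find a short data structure for the \emph{honest} proof. We show that for a Kronecker product $K$ as above, every entry of $Kh$ can be computed from $N^{O(\delta\log(1/\delta))}$ entries of $h$ and of a summary of length $O(kN^{1-\delta^2/2})$.

Apart from the small redundancy of the tensor code, every table in our proof is obtained from the assignment by at most three Kronecker products, with local operations in between. So we store only the assignment, the redundancy and the summaries. The folding is what makes this affordable: each view needs its own summary, and there are only polylogarithmically many views.

\subsection*{Short PCPs: historical background and techniques}

The length of PCPs was studied already by Babai, Fortnow, Levin and Szegedy \cite{BFLS}, before the PCP theorem \cite{AS,ALMSS}. Polishchuk and Spielman \cite{PS} obtained nearly linear length with constant locality. After further progress, including the PCPs of proximity of \cite{BGHSV}, the works of Ben-Sasson and Sudan \cite{BS08} and of Dinur \cite{Din07} reached quasi-linear length.

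The closest earlier work is \cite{BKKMS}. It uses tensor powers of transitive algebraic geometry codes, with a non-uniform verifier. Each further tensor factor reduces the locality and costs a constant factor in length. If interaction is allowed, linear length and constant locality can be had together \cite{BCGRS}, and for a large class of relations Ron-Zewi and Rothblum \cite{RR} approach the length of the witness. Our proofs are not interactive.

For codes, as opposed to proofs, high rate with subpolynomial locality was achieved in \cite{KMRS}, and constant rate with constant locality in \cite{DELLM,PK}. A PCP must in addition handle multiplication and arbitrary wiring. The standard treatment of wiring alone writes down logarithmically many permuted copies of the witness.

Several of our ingredients are standard. Routing networks in PCPs go back to \cite{BFLS,PS}. Subspace polynomials, and zero testing by division, are used as in \cite{BS08}. Puncturing a tensor code to recover its rate appears in Meir's work \cite{Meir}, and checking a linear map along one axis of a tensor code is related to the code switching of \cite{RR}. The tensor test is due to Ben-Sasson and Sudan \cite{BS06} and Viderman \cite{Vid}.

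\subsection*{Matrix Rigidity}

Our data structure comes from the theory of rigidity. Alman and Williams \cite{AW} proved that the Walsh--Hadamard matrix is the sum of a sparse matrix and a matrix of low rank, using the concentration of the cube around its middle layer. Alman \cite{Alm} extended this to Kronecker products by factoring them through the disjointness matrix. We use both ideas.

Such a decomposition is not enough for us. It yields a short summary, but an entry of the output may depend on the whole summary; see \cite{DGW} for the relation between rigidity and data structures. We make the low rank part local by a greedy covering design. Covering designs serve a similar purpose in private information retrieval with preprocessing \cite{BIM}.

\section{Preliminaries}

\subsection{Routing}
Let $e_1,\dots,e_k$ be the standard basis of $\F_2^k$. A permutation $\sigma$ of $\F_2^k$ is a \emph{switch layer in direction $j$} if $\sigma(p)\in\{p,p+e_j\}$ for all $p$.

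\begin{lemma}[\cite{Benes,Wak}]\label{lem:benes}
Every permutation of $\F_2^k$ is a composition of $2k-1$ switch layers. The layers can be found in time polynomial in $2^k$.
\end{lemma}

\subsection{Tensor Codes}
We write $\dist$ for relative Hamming distance. Given linear codes $C_i\subseteq\F^{\Gamma_i}$, the code $C_1\otimes\dots\otimes C_m$ consists of the functions on $\Gamma=\Gamma_1\times\dots\times\Gamma_m$ whose restriction to each line along axis $i$ is in $C_i$, for every $i$. Its relative distance is the product of the relative distances. If $\Enc_i$ is a linear encoding map for $C_i$, then $\Enc_1\otimes\dots\otimes\Enc_m$ is one for the tensor code.

\begin{lemma}[Tensor test \cite{BS06,Vid}]\label{lem:tensor}
Suppose each $C_i$ has relative distance at least $\theta$. There is a test for $C=C_1\otimes\dots\otimes C_m$ that reads one subgrid with at most two free axes, accepts all codewords, and rejects every $W\in\F^\Gamma$ with probability at least $(\theta/2)^{6m}\dist(W,C)$. Its randomness is a uniform point of $\Gamma$ and at most $m$ uniform choices from $\{1,2,3\}$.
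\end{lemma}

We include a proof in Appendix~\ref{app:tensor}.

\section{The Folded Cube}

Fix $k\ge3$ and $N=2^k$. Let $\F$ be the smallest field of characteristic two with at least $5kN$ elements.

\begin{definition}[Folded Cube]
Fix $e_1,\dots,e_k\in\F$ that are linearly independent over $\F_2$, and let $H$ be their span. We identify $p=\sum_i p_ie_i\in H$ with $(p_1,\dots,p_k)\in\{0,1\}^k$.
\begin{itemize}
\item The \emph{vertices} are $\Omega=\cR+H$, where $\cR\subseteq\F$ represents $5k$ distinct cosets of $H$.
\item The \emph{edges in direction $i$} are the pairs $\{z,z+e_i\}$. They form $5k$ cubes $\beta+H$, one for each $\beta\in\cR$.
\item With $V_i$ the span of $\{e_j:j\ne i\}$, the \emph{coordinates} are the polynomials
\[
y_i(z)=\prod_{v\in V_i}\frac{z+v}{e_i+v}\quad(1\le i\le k),\qquad\qquad \tau(z)=\prod_{p\in H}(z+p).
\]
\end{itemize}
\end{definition}

\begin{claim}\label{claim:coords}
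The polynomials $y_i$ and $\tau$ are additive, of degrees $N/2$ and $N$. For $p\in H$ we have $y_i(p)=p_i$. The values $\tau(\beta)$, $\beta\in\cR$, are distinct. There are $c_i\in\F$ with $y_i^2=y_i+c_i\tau$.
\end{claim}

\begin{proof}
Let $P$ be the monic polynomial whose roots are an $\F_2$-subspace $V$. For fixed $z'$, the polynomial $P(z+z')+P(z)+P(z')$ has degree less than $|V|$ in $z$ and vanishes on $V$. So it is zero, and $P$ is additive. Now $y_i(e_i)=1$ and $y_i(e_j)=0$ for $j\neq i$, which gives $y_i(p)=p_i$. The kernel of $\tau$ is $H$, so $\tau$ separates cosets. Finally, $y_i^2+y_i$ has degree $N$ and vanishes on $H$, so it is a scalar multiple of $\tau$.
\end{proof}

\begin{definition}[Extension]
A \emph{table} is a function $f:H\to\F$. Its \emph{extension} is the univariate polynomial
\[
\hat f(z)=\sum_{p\in H}f(p)\prod_{i=1}^k\bigl(1+p_i+y_i(z)\bigr).
\]
For $\gamma\in\F^k$ and $\beta\in\cR$ let
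\[
K(\gamma)=\bigotimes_{i=1}^k\begin{pmatrix}1+\gamma_i&\gamma_i\\ \gamma_i&1+\gamma_i\end{pmatrix},
\qquad K_\beta=K\bigl(y_1(\beta),\dots,y_k(\beta)\bigr).
\]
\end{definition}

The products in the definition of $\hat f$ form the Lagrange basis of the multilinear polynomials in $y_1,\dots,y_k$. Thus the extensions are exactly the multilinear polynomials in the $y_i$.

\begin{lemma}[Local views]\label{lem:views}
For every table $f$ we have $\hat f|_H=f$ and $\deg\hat f\le kN/2$. For $e\in H$, the extension of $p\mapsto f(p+e)$ is $\hat f(z+e)$. For $\beta\in\cR$ and $p\in H$,
\[
\hat f(\beta+p)=(K_\beta f)(p),\qquad\text{and}\qquad K_\beta^2=I .
\]
\end{lemma}

\begin{proof}
The first statements follow from Claim~\ref{claim:coords}, in particular from $y_i(z+e)=y_i(z)+e^{(i)}$, where $e^{(i)}$ is the $i$-th coordinate of $e$. The coefficient of $f(p')$ in $\hat f(\beta+p)$ is $\prod_i(1+y_i(\beta)+p_i+p_i')$, which is the $(p,p')$ entry of $K_\beta$. In characteristic two, each $2\times2$ factor squares to the identity.
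\end{proof}

\paragraph{Constraints.}
A \emph{constraint} $\Phi$ is a polynomial of degree at most $4$ in terms of the form $f(p+e)$, where $f$ is a table and $e\in H$ is a constant. It \emph{holds} if it vanishes for all $p\in H$. Replacing each term $f(p+e)$ by $\hat f(z+e)$ gives a univariate polynomial $\Phi^*(z)$, which agrees with $\Phi$ on $H$. For $\beta\in\cR$ let $\Phi_\beta$ be the table $p\mapsto\Phi^*(\beta+p)$.

\begin{lemma}[Division]\label{lem:division}
There are scalars $\lambda_{j,\beta}$, depending only on the folded cube, with the following property. Consider the equation
\begin{equation}\label{eq:div}
\Phi^*(z)=\sum_{j=1}^{2k}\tau(z)^j\,\hat g_j(z).
\end{equation}
\begin{enumerate}
\item If $\Phi$ holds, then \eqref{eq:div} is true for all $z$, with the tables $g_j=\sum_{\beta\in\cR}\lambda_{j,\beta}K_\beta\Phi_\beta$.
\item If $\Phi$ does not hold, then for all tables $g_1,\dots,g_{2k}$, \eqref{eq:div} fails for at least half of the points $z\in\Omega$.
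\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:views}, $\Phi^*$ is a polynomial in $y_1,\dots,y_k$ of degree at most $4$ in each. By the relation $y_i^2=y_i+c_i\tau$, each of $1,y_i,\dots,y_i^4$ is a combination of $1$ and $y_i$ whose coefficients are polynomials in $\tau$ of degree at most $2$. Hence $\Phi^*=\sum_{j=0}^{2k}\tau^j\hat g_j$ for some tables $g_0,\dots,g_{2k}$. Restricting to $H$ gives $g_0=\Phi$, which is zero if $\Phi$ holds.

On $\beta+H$ the polynomial $\tau$ is constant, so $\Phi_\beta=K_\beta\sum_j\tau(\beta)^jg_j$. Applying $K_\beta$ gives
\[
K_\beta\Phi_\beta=\sum_{j=0}^{2k}\tau(\beta)^jg_j .
\]
The values $\tau(\beta)$ are distinct. Inverting the Vandermonde matrix of $2k+1$ of them gives the scalars $\lambda_{j,\beta}$, and proves the first item.

For the second item, the difference of the two sides of \eqref{eq:div} has degree at most $2kN+kN/2=|\Omega|/2$. It is a nonzero polynomial, because on $H$ it equals $\Phi$.
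\end{proof}

\section{A Proof System on the Folded Cube}\label{sec:system}

Let $\varphi,n,M,s,\delta$ be as in Theorem~\ref{thm:main}. Let $N=2^k$ be the least power of two that is at least $4M+n$. Then $s\le N\le 8s$. Since $\log k/k$ is decreasing,
\begin{equation}\label{eq:delta}
\delta^2k\ge36\log k .
\end{equation}
In this section we describe a proof of quasi-linear length. It will be compressed in Section~\ref{sec:concrete}.

\subsection{The Tables and Their Encoding}

\begin{lemma}[Arithmetization]\label{lem:arith}
From $\varphi$ one can compute in polynomial time a surjection $v:H\to[n]$ and $2k$ constraints in unknown tables $f_0,\dots,f_{2k-2}$ and some known tables. Each constraint has three terms that involve unknown tables, and the following hold.
\begin{enumerate}
\item If $x$ satisfies $\varphi$, the constraints have a solution with $f_0(p)=x_{v(p)}$. In this solution each $f_\ell(p)$ is a bit of $x$, whose index depends only on $\varphi,\ell,p$.
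\item For every $\F$-valued solution and every $x\in\{0,1\}^n$, some satisfying assignment differs from $x$ in at most $|\{p:f_0(p)\ne x_{v(p)}\}|$ places.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeat literals so that each clause has exactly three. Give each clause its own square $\{p,p+e_1,p+e_2,p+e_1+e_2\}$, and let $v$ map its first three corners to the variables of the clause. At the first corner $p$ put $u(p)=1$, and let $a_1(p),a_2(p),a_3(p)\in\{0,1\}$ be the values that satisfy the three literals. Elsewhere, these four known tables are zero. At least $n$ positions are left, so $v$ extends to a surjection. The first constraint is
\[
u(p)\,\bigl(f_0(p)+a_1(p)\bigr)\bigl(f_0(p+e_1)+a_2(p)\bigr)\bigl(f_0(p+e_2)+a_3(p)\bigr).
\]
Choose a permutation of $H$ whose cycles are the fibers of $v$. By Lemma~\ref{lem:benes}, write it as $\sigma_1\circ\dots\circ\sigma_{2k-1}$, where $\sigma_\ell$ is a switch layer in direction $j(\ell)$. Let $u_\ell$ be the indicator of the points moved by $\sigma_\ell$. For $1\le\ell\le2k-1$ take the constraint
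\[
f_\ell(p)+f_{\ell-1}(p)+u_\ell(p)\bigl(f_{\ell-1}(p)+f_{\ell-1}(p+e_{j(\ell)})\bigr),
\]
where $f_{2k-1}$ stands for $f_0$. It holds exactly when $f_\ell=f_{\ell-1}\circ\sigma_\ell$.

For the first item take $f_\ell=f_0\circ\sigma_1\circ\dots\circ\sigma_\ell$. For the second, the routing constraints imply that $f_0$ is constant on the fibers of $v$. Let $x'_i$ be its value on $v^{-1}(i)$ if this value is in $\{0,1\}$, and let $x_i'=0$ otherwise. The first constraint shows that $x'$ satisfies every clause. If $x'_i\ne x_i$, then $f_0(p)\ne x_i$ for all $p\in v^{-1}(i)$.
\end{proof}

The \emph{base tables} are $f_0,\dots,f_{2k-2}$, together with tables $g_1,\dots,g_{2k}$ for each constraint, as in Lemma~\ref{lem:division}. There are at most $5k^2$ of them.

\paragraph{The tensor code.}
Let
\[
m=\lceil1/\delta\rceil,\qquad \eps=N^{-\delta^2/2},\qquad\theta=\eps/2 .
\]
Split the $k$ directions into $m$ blocks of sizes $k_i\in\{\lfloor k/m\rfloor,\lceil k/m\rceil\}$. Then $H=H_1\times\dots\times H_m$ and $K_\beta=K_{\beta,1}\otimes\dots\otimes K_{\beta,m}$. By \eqref{eq:delta} we have $m\le k$, $2\eps m\le1$, and $\delta^2k/2\le k_i\le\delta k+1$. In particular $\eps|H_i|\ge1$.

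Let $C_i$ be a Reed--Solomon code over $\F$ of dimension $|H_i|$, on a set $\Gamma_i\supseteq H_i$ of size $|H_i|+\lceil\eps|H_i|\rceil$. Its relative distance is at least $\theta$. Let $\Enc_i$ be its encoding that is systematic on $H_i$, and put $\Enc=\bigotimes_i\Enc_i$ and $\Gamma=\prod_i\Gamma_i$. Then $\Enc(h)|_H=h$. Since $|\Gamma_i|\le(1+2\eps)|H_i|$,
\begin{equation}\label{eq:sizes}
|\Gamma_i|\le4N^\delta,\qquad|\Gamma\setminus H|\le4\eps mN,\qquad|\Gamma|\le3N .
\end{equation}

\paragraph{The arrays.}
An \emph{array} is a function $\Gamma\to\F$. For each base table $h$ the proof contains an array $W_h$, and arrays $W_{h,\beta,i}$ for $\beta\in\cR$ and $1\le i\le m$. We write $W_{h,\beta,0}=W_h$. There are $O(k^4)$ arrays. Given a satisfying assignment, the honest prover takes the base tables from Lemmas~\ref{lem:arith} and~\ref{lem:division}, and sets
\begin{equation}\label{eq:honest}
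W_{h,\beta,i}=\Enc(K_{\beta,\le i}\,h),\qquad K_{\beta,\le i}=K_{\beta,1}\otimes\dots\otimes K_{\beta,i}\otimes I\otimes\dots\otimes I .
\end{equation}
Note that $K_{\beta,\le i}=K(\gamma)$, where $\gamma_j=y_j(\beta)$ in the first $i$ blocks and $\gamma_j=0$ elsewhere.

\subsection{The Local Tests}

There are three kinds of tests.
\begin{enumerate}
\item (Tensor test, one for each array.) Run the test of Lemma~\ref{lem:tensor}.
\item (Step test, one for each $h$, $\beta$ and $i\ge1$.) Choose a uniform line of $\Gamma$ along axis $i$, and read $W_{h,\beta,i-1}$ and $W_{h,\beta,i}$ on it. Accept if they are $\Enc_i(w)$ and $\Enc_i(K_{\beta,i}w)$ for some $w$.
\item (Constraint test, one for each $\Phi$.) Choose a uniform $z=\beta+p\in\Omega$, and accept if \eqref{eq:div} is true at $z$. For a base table $h$, use $W_{h,\beta,m}(p+e)$ as the value of $\hat h(z+e)$. Compute the extensions of the known tables directly.
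\end{enumerate}
Put
\[
\alpha=(\theta/2)^{6m},\qquad\eta=\frac{\theta^m}{100kN^\delta}.
\]
We have $m\le2/\delta$, and by \eqref{eq:delta} both $1/\delta$ and $\log k$ are at most $\delta k$. Therefore
\begin{equation}\label{eq:gap}
1/(\alpha\eta)=N^{O(\delta)} .
\end{equation}
By \eqref{eq:sizes}, running every test once reads $N^{O(\delta)}$ entries in total.

\begin{theorem}[Local Checkability]\label{thm:system}
The honest arrays pass all the tests with probability $1$. Conversely, suppose each test rejects a given collection of arrays with probability less than $\alpha\eta$. Then the constraints have a solution in which $f_0$ differs from $W_{f_0}|_H$ in at most $3\eta N$ places.
\end{theorem}

For the converse, decode each array $W$ to a table $D(W)$ such that $\Enc(D(W))$ is a closest codeword to $W$. The following two propositions assume that every array is within distance $\eta$ of its closest codeword.

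\begin{proposition}\label{prop:step}
If $D(W_{h,\beta,i})$ is not obtained from $D(W_{h,\beta,i-1})$ by applying $K_{\beta,i}$ along axis $i$, then the step test for $(h,\beta,i)$ rejects with probability at least $\theta^m/2$.
\end{proposition}

\begin{proposition}\label{prop:constraint}
Suppose $D(W_{h,\beta,m})=K_\beta D(W_h)$ for all $h$ and $\beta$. If a constraint does not hold for the tables $D(W_h)$, then its test rejects with probability at least $1/4$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:system} assuming Propositions~\ref{prop:step} and~\ref{prop:constraint}]
The honest arrays are codewords. They pass the step tests, because $K_{\beta,i}$ acts along axis $i$ and so commutes with the encodings along the other axes. They pass the constraint tests by Lemmas~\ref{lem:views} and~\ref{lem:division}.

Now suppose each test rejects with probability less than $\alpha\eta$. By Lemma~\ref{lem:tensor}, each array is within distance $\eta$ of a codeword. Since $\alpha\eta\le\theta^m/2$, Proposition~\ref{prop:step} and induction on $i$ give $D(W_{h,\beta,i})=K_{\beta,\le i}D(W_h)$. Since $\alpha\eta\le1/4$, Proposition~\ref{prop:constraint} shows that the tables $D(W_{f_\ell})$ satisfy all the constraints. The encoding is systematic, so $D(W_{f_0})$ and $W_{f_0}|_H$ differ in at most $\eta|\Gamma|\le3\eta N$ places.
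\end{proof}

It remains to prove the propositions. The first is where commutation turns one violation into many.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $E\ne0$ be the difference between $D(W_{h,\beta,i})$ and the table obtained from $D(W_{h,\beta,i-1})$ by applying $K_{\beta,i}$ along axis $i$. Encode $E$ along all axes other than $i$. For some value of the $i$-th coordinate, the result is a nonzero codeword of $\bigotimes_{j\ne i}C_j$. So the result is nonzero on at least a $\theta^{m-1}$ fraction of the lines along axis $i$. By commutation, these are exactly the lines on which the two closest codewords fail the step test.

Each of the two arrays differs from its closest codeword somewhere on at most an $\eta|\Gamma_i|\le4\eta N^\delta$ fraction of the lines. The test therefore rejects with probability at least $\theta^{m-1}-8\eta N^\delta\ge\theta^m/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:constraint}]
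By the assumption and Lemma~\ref{lem:views}, the closest codeword to $W_{h,\beta,m}$ has at $p\in H$ the value of the extension of $D(W_h)$ at $\beta+p$. If the test read these codewords, it would reject with probability at least $1/2$, by Lemma~\ref{lem:division}. It reads $2k+3\le3k$ entries. Given $\beta$, each of them is uniform in $H$, and so differs from the codeword with probability at most $\eta|\Gamma|/N\le3\eta$. The test thus rejects with probability at least $1/2-9k\eta\ge1/4$.
\end{proof}

\section{A Concrete Construction}\label{sec:concrete}

We now represent the arrays of the previous section by a short string, and prove the main theorem.

\begin{theorem*}[Restatement of Theorem~\ref{thm:main}]
For $6\sqrt{\log\log s/\log s}\le\delta\le1/10$, 3CNF formulas of size $s$ have a verifier with $O(\log s)$ coins and locality $s^{O(\delta\log(1/\delta))}$, whose proof is the assignment and at most $s^{1-\delta^2/4}$ further bits. It has perfect completeness, and it rejects with probability at least $1/2$ when no satisfying assignment is within Hamming distance $s^{1-\delta}$.
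\end{theorem*}

The proof relies on the following lemma, which is proved in Section~\ref{sec:summaries}.

\begin{lemma}[Good summaries]\label{lem:summary}
Let $k^{-1/2}\le\delta\le1/10$. There is $t=N^{O(\delta\log(1/\delta))}$ with the following property. For every $\gamma\in\F^k$ there is a linear map $S_\gamma$, from tables to vectors of at most $15kN^{1-\delta^2/2}$ field elements, such that each entry of $K(\gamma)h$ is a fixed linear combination of at most $t$ entries of $h$ and $S_\gamma h$. The map and the combinations can be computed in time polynomial in $N$.
\end{lemma}

We call $S_\gamma h$ the \emph{summary} for $K(\gamma)h$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The string.} The honest $\pi$ consists of
\begin{itemize}
\item the entries on $\Gamma\setminus H$ of all the honest arrays;
\item the summary for $K_{\beta,\le i}h$, for each base table $h$, each $\beta$ and each $i\ge1$;
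\item the summary for $K_\beta\Phi_\beta$, for each constraint $\Phi$ and each $\beta$.
\end{itemize}
There are $O(k^4)$ items. By \eqref{eq:sizes} and Lemma~\ref{lem:summary}, each has $O(kN^{1-\delta^2/2})$ field elements, and a field element takes $O(k)$ bits. By \eqref{eq:delta}, $N^{\delta^2/4}\ge k^9$. So the length is
\[
O\bigl(k^6N^{1-\delta^2/2}\bigr)=O\bigl(k^{-3}N^{1-\delta^2/4}\bigr)\le s^{1-\delta^2/4}
\]
for large $s$. The string is computable in polynomial time from $\varphi$ and $x$.

\emph{The arrays of a string.} Let $(x,\pi)$ be an arbitrary string of this format. Define tables by the rules below, in order. Whenever a rule uses Lemma~\ref{lem:summary}, it takes the summary from $\pi$, whether or not that summary is correct. The last column bounds the number of symbols of $(x,\pi)$ on which one entry depends.
\[
\begin{array}{lll}
\text{table}&\text{rule}&\text{symbols}\\ \hline
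f_\ell&\text{the bit of $x$ specified in Lemma~\ref{lem:arith}}&1\\
K_{\beta,\le i}f_\ell&\text{Lemma~\ref{lem:summary}}&t\\
\Phi_\beta&\text{evaluate $\Phi^*$ from three entries of the tables $K_{\beta,\le m}f_\ell$}&3t\\
K_\beta\Phi_\beta&\text{Lemma~\ref{lem:summary}}&3t^2\\
g_j&\sum_\beta\lambda_{j,\beta}K_\beta\Phi_\beta&15kt^2\\
K_{\beta,\le i}g_j&\text{Lemma~\ref{lem:summary}}&15kt^3
\end{array}
\]
These tables define the arrays on $H$. The entries on $\Gamma\setminus H$ are read from $\pi$. The construction has three properties.
\begin{enumerate}
\item Every string defines one fixed collection of arrays, with $W_{f_0}(p)=x_{v(p)}$ for $p\in H$.
\item The honest string defines the honest arrays \eqref{eq:honest}.
\item Each entry of each array is determined by $O(k^2t^3)$ bits of the string, at positions that do not depend on the string.
\end{enumerate}

\emph{The verifier.} One \emph{round} runs every test of Section~\ref{sec:system} once on these arrays. The randomness of each test is a uniform element of a set of size $\mathrm{poly}(N)$. We derive it from a seed of $O(\log N)$ bits, by reduction modulo the size of the set, so that each outcome keeps at least half of its probability. All tests in a round use the same seed.

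The verifier runs $r=\lceil4/(\alpha\eta)\rceil$ rounds with pairwise independent seeds, and accepts if all tests accept. This takes $O(\log s)$ coins and polynomial time. By \eqref{eq:gap}, the number of bits read is
\[
r\cdot N^{O(\delta)}\cdot O(k^2t^3)=s^{O(\delta\log(1/\delta))}.
\]

\emph{Correctness.} Completeness follows from the second property and Theorem~\ref{thm:system}. For soundness, suppose no satisfying assignment is within Hamming distance $s^{1-\delta}$ of $x$. We have $3\eta N\le s^{1-\delta}$. So by the first property, Theorem~\ref{thm:system} and Lemma~\ref{lem:arith}, some test rejects with probability at least $\alpha\eta$ under uniform randomness. A round therefore rejects with some probability $\rho\ge\alpha\eta/2$. By Chebyshev's inequality, all $r$ rounds accept with probability at most $1/(r\rho)\le1/2$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:circuit} and~\ref{cor:ldpc}]
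For a formula of size $s$ take $\delta=6\sqrt{\log\log s/\log s}$. Then $s^{1-\delta^2/4}=s/\log^9s$, and the locality is $2^{O(\sqrt{\log s}(\log\log s)^{3/2})}$.

A circuit with $s$ inputs and gates translates to a 3CNF formula with one variable for each of them, and with $O(s)$ clauses. This gives Corollary~\ref{cor:circuit}.

The parity checks of $C$ translate to a 3CNF formula of size $s=O(n)$, using additional variables for partial sums. Each additional variable is a sum of $O(1)$ bits of the word, so the tester computes it when needed, and it is not stored. Since $s^{1-\delta}\le n2^{-\sqrt{\log n}}$ for large $n$, Corollary~\ref{cor:ldpc} follows.
\end{proof}

\section{Good Summaries for Kronecker Products}\label{sec:summaries}

In this section we prove Lemma~\ref{lem:summary}. We identify points of $H$ with subsets of $[k]$, and write $\gamma^a=\prod_{i\in a}\gamma_i$. Call $a$ \emph{light} if $|a|\le(1/2-\delta)k$, and \emph{heavy} if $|a|\ge(1/2+\delta)k$.

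\subsection{Covering the Light Sets}

\begin{claim}\label{claim:cover}
Let $b=\lfloor\delta k/2\rfloor$. One can construct, in time polynomial in $N$, a family $\cB$ of $b$-element subsets of $[k]$ such that every light set is disjoint from some member of $\cB$, and
\[
|\cB|\le2k\left(\frac{2}{1+\delta}\right)^b .
\]
\end{claim}

\begin{proof}
A uniform $b$-element set avoids a given light set $a$ with probability
\[
\prod_{i=0}^{b-1}\frac{k-|a|-i}{k-i}\ \ge\ \left(\frac{(1/2+\delta)k-b}{k}\right)^b\ \ge\ \left(\frac{1+\delta}{2}\right)^b=:\mu .
\]
So for any collection of light sets, some $b$-element set avoids a $\mu$ fraction of them, and exhaustive search finds one. Choose sets greedily in this way. After $\lceil k/\mu\rceil\le2k/\mu$ steps, at most $2^ke^{-k}<1$ light sets remain.
\end{proof}

The point is that $|\cB|$ is smaller than $2^b$ by a factor of about $(1+\delta)^b$. One table on $k-b$ coordinates for each member of $\cB$ therefore takes much less space than a single table on $H$.

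\subsection{Triangular Products}

Let $\Lambda(\gamma)=\bigotimes_i\left(\begin{smallmatrix}1&0\\ \gamma_i&1\end{smallmatrix}\right)$, so that
\[
(\Lambda(\gamma)h)(p)=\sum_{a\subseteq p}\gamma^{p\setminus a}h(a).
\]

\begin{claim}\label{claim:triangular}
There is a linear summary of $h$ with at most $5kN^{1-\delta^2/2}$ entries, such that each entry of $\Lambda(\gamma)h$ is a fixed linear combination of at most $t_0=N^{O(\delta\log(1/\delta))}$ entries of $h$ and of the summary.
\end{claim}

\begin{proof}
For each light $a$ fix a set $B(a)\in\cB$ disjoint from it. The summary has two parts.
\begin{itemize}
\item The values $(\Lambda(\gamma)h)(p)$ for heavy $p$. By Hoeffding's inequality there are at most $Ne^{-2\delta^2k}\le N^{1-\delta^2/2}$ of them.
\item For each $B\in\cB$ and each $q\subseteq[k]\setminus B$, the value
\[
T_B(q)=\sum_{\substack{a\subseteq q\text{ light}\\ B(a)=B}}\gamma^{q\setminus a}h(a).
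\]
Since $1+\delta\ge2^\delta$, their number is $|\cB|2^{k-b}\le2kN(1+\delta)^{-b}\le4kN^{1-\delta^2/2}$.
\end{itemize}
If $p$ is heavy, the required entry is in the summary. Suppose it is not. For a light $a$ with $B(a)=B$, we have $a\subseteq p$ if and only if $a\subseteq p\setminus B$. In that case $p\setminus a$ is the disjoint union of $p\cap B$ and $(p\setminus B)\setminus a$. Hence
\[
(\Lambda(\gamma)h)(p)=\sum_{B\in\cB}\gamma^{p\cap B}\,T_B(p\setminus B)\;+\sum_{\substack{a\subseteq p\\ a\text{ not light}}}\gamma^{p\setminus a}h(a).
\]
The first sum has at most $2k\,2^{\delta k/2}$ terms. In the second sum $|p\setminus a|<2\delta k$, so it has at most $\sum_{j\le2\delta k}\binom kj\le(e/2\delta)^{2\delta k}$ terms. Since $\delta k\ge\sqrt k$, the total is $N^{O(\delta\log(1/\delta))}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:summary}}

\begin{proof}
In characteristic two,
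\[
\begin{pmatrix}1+\gamma_i&\gamma_i\\ \gamma_i&1+\gamma_i\end{pmatrix}
=\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&\gamma_i\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
Let $J$ be the permutation of $H$ that replaces each set by its complement, and let $\mathbf 1=(1,\dots,1)$. Taking Kronecker products gives
\[
K(\gamma)=\Lambda(\mathbf 1)\cdot J\Lambda(\gamma)J\cdot\Lambda(\mathbf 1).
\]
Apply Claim~\ref{claim:triangular} to each of the three triangular factors, with the table to which that factor is applied. Let $S_\gamma h$ be the concatenation of the three summaries. It is linear in $h$, and has at most $15kN^{1-\delta^2/2}$ entries. Substituting the three formulas into one another expresses each entry of $K(\gamma)h$ through at most $t=t_0^3$ entries of $h$ and $S_\gamma h$. All the maps involved are explicit matrices of size polynomial in $N$.
\end{proof}

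\begin{remark}
The size of the summary is governed by $\delta^2k$, and the locality by $\delta k$. A saving in length requires $\delta^2k\gtrsim1$, so this method stops at locality about $2^{\sqrt{\log s}}$. We do not know whether some other folded code has summaries of polylogarithmic locality.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Alm} J. Alman. Kronecker products, low-depth circuits, and low-complexity rigidity. STOC 2021.

\bibitem{AW} J. Alman and R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.

\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. J. ACM, 1998.

\bibitem{AS} S. Arora and S. Safra. Probabilistic checking of proofs: a new characterization of NP. J. ACM, 1998.

\bibitem{BFLS} L. Babai, L. Fortnow, L. Levin and M. Szegedy. Checking computations in polylogarithmic time. STOC 1991.

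\bibitem{BIM} A. Beimel, Y. Ishai and T. Malkin. Reducing the servers' computation in private information retrieval: PIR with preprocessing. J. Cryptology, 2004.

\bibitem{BCGRS} E. Ben-Sasson, A. Chiesa, A. Gabizon, M. Riabzev and N. Spooner. Interactive oracle proofs with constant rate and query complexity. ICALP 2017.

\bibitem{BGHSV} E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan and S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. SIAM J. Comput., 2006.

\bibitem{BHR} E. Ben-Sasson, P. Harsha and S. Raskhodnikova. Some 3CNF properties are hard to test. SIAM J. Comput., 2005.

\bibitem{BKKMS} E. Ben-Sasson, Y. Kaplan, S. Kopparty, O. Meir and H. Stichtenoth. Constant rate PCPs for circuit-SAT with sublinear query complexity. J. ACM, 2016.

\bibitem{BS06} E. Ben-Sasson and M. Sudan. Robust locally testable codes and products of codes. Random Structures and Algorithms, 2006.

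\bibitem{BS08} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. SIAM J. Comput., 2008.

\bibitem{Benes} V. E. Bene\v{s}. Mathematical Theory of Connecting Networks and Telephone Traffic. Academic Press, 1965.

\bibitem{Din07} I. Dinur. The PCP theorem by gap amplification. J. ACM, 2007.

\bibitem{DELLM} I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes. Locally testable codes with constant rate, distance, and locality. arXiv:2111.04808; STOC 2022.

\bibitem{DGW} Z. Dvir, A. Golovnev and O. Weinstein. Static data structure lower bounds imply rigidity. STOC 2019.

\bibitem{KMRS} S. Kopparty, O. Meir, N. Ron-Zewi and S. Saraf. High-rate locally correctable and locally testable codes with sub-polynomial query complexity. J. ACM, 2017.

\bibitem{Meir} O. Meir. Combinatorial construction of locally testable codes. SIAM J. Comput., 2009.

\bibitem{PK} P. Panteleev and G. Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. STOC 2022.

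\bibitem{PS} A. Polishchuk and D. Spielman. Nearly-linear size holographic proofs. STOC 1994.

\bibitem{RR} N. Ron-Zewi and R. Rothblum. Local proofs approaching the witness length. FOCS 2020.

\bibitem{Vid} M. Viderman. A combination of testability and decodability by tensor products. Random Structures and Algorithms, 2015.

\bibitem{Wak} A. Waksman. A permutation network. J. ACM, 1968.

\end{thebibliography}

\appendix
\section{Testing Tensor Codes}\label{app:tensor}

We prove Lemma~\ref{lem:tensor}. The argument is that of \cite{BS06,Vid}. As in \cite{DELLM}, we phrase it in terms of disputes between local views, which spread because of local distance.

\begin{claim}\label{claim:three}
Let $D_j\subseteq\F^{Y_j}$, $j=1,2,3$, be linear codes of relative distance at least $\mu$, and let $W$ be a function on $Y_1\times Y_2\times Y_3$. Choose a slice by fixing a uniformly chosen coordinate to a uniform value. Let $\Delta$ be the expected distance of $W$ on this slice from the tensor product of the other two codes. Then
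\[
\Delta\ge\frac{\mu^3}{9}\dist(W,D_1\otimes D_2\otimes D_3).
\]
\end{claim}

\begin{proof}
For each slice $S$ let $W_S$ be a closest codeword to $W|_S$. Call a point \emph{disputed} if the three slices through it do not all give it the same value. At such a point one of them disagrees with $W$, so at most a $3\Delta$ fraction of the points are disputed. Call a slice \emph{bad} if at least a $\mu^2/2$ fraction of its points are disputed. In each direction, at most a $6\Delta/\mu^2$ fraction of the slices are bad. If $6\Delta/\mu^2\ge\mu$ the claim holds, so assume otherwise.

Suppose that two crossing slices $S,S'$ disagree on their common line. Their restrictions to it are distinct codewords, so they disagree on at least a $\mu$ fraction of it. At each of these points, the slice $S''$ of the third direction disagrees with $S$ or with $S'$. It then disagrees with that slice on at least a $\mu$ fraction of the line they share. Different slices $S''$ give disjoint lines. So the fractions of disputed points in $S$ and in $S'$ add up to at least $\mu^2$, and one of the two is bad.

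Let $Y_j'\subseteq Y_j$ index the slices that are not bad. It omits less than a $\mu$ fraction of $Y_j$, so restriction to $Y_j'$ is injective on $D_j$. By the previous paragraph, the slices that are not bad agree with each other on $Y_1'\times Y_2'\times Y_3'$. They define there a word in the tensor product of the restricted codes, which extends to some $c\in D_1\otimes D_2\otimes D_3$. By injectivity, $c|_S=W_S$ for every slice $S$ that is not bad. Averaging over the slices of one direction gives
\[
\dist(W,c)\le6\Delta/\mu^2+3\Delta\le9\Delta/\mu^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tensor}]
We use induction on $m$. If $m\le2$, read the whole word and check membership.

For $m\ge3$, split the axes into three groups of sizes $\lfloor m/3\rfloor$ or $\lceil m/3\rceil$. Choose one group uniformly, fix its coordinates uniformly, and run the test recursively on the resulting slice. The slice has at most $m-\lfloor m/3\rfloor$ axes. By induction and Claim~\ref{claim:three} with $\mu=\theta^{\lceil m/3\rceil}$, the rejection probability is at least
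\[
(\theta/2)^{6(m-\lfloor m/3\rfloor)}\cdot\frac{\theta^{3\lceil m/3\rceil}}{9}\cdot\dist(W,C)\ \ge\ (\theta/2)^{6m}\dist(W,C).
\]
The inequality uses $\lceil m/3\rceil\le2\lfloor m/3\rfloor$ and $9\le2^6$. Each coordinate is fixed at most once, so all the fixed values can be taken from one uniform point of $\Gamma$.
\end{proof}

\end{document}
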